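\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}
\def\EE{\mathbf E}\def\M{\mathcal M}\def\T{\mathcal T}\def\Sc{\mathcal S}
\def\poly{\operatorname{poly}}\def\eps{\varepsilon}

\begin{document}
\title{The multiple term return times theorem near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for each $k$ there is $A$ such that Rudolph's $k$-term Return Times Theorem, and the associated maximal inequality, hold for functions in $L\log^AL$. In particular the theorem holds for arbitrary exponents $p_1,\dots,p_k>1$. It is known to fail in $L^1$.
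\end{abstract}
\maketitle

\section{Introduction}

A pointwise theorem for multilinear ergodic averages is usually proved first for bounded functions. H\"older's inequality and the maximal ergodic theorem then extend it to exponents whose reciprocals add up to at most one. For return times averages this restriction looks artificial. The functions are evaluated at independent points, so each average is integrable as soon as each function is. Here we remove the restriction for any number of functions.

By a \emph{system} we mean a Lebesgue probability space $X$ with an invertible measure preserving transformation $\tau$. We study the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=0}^{N-1}f_1(\tau_1^nx_1)f_2(\tau_2^nx_2)\cdots f_k(\tau_k^nx_k).
\end{equation}
We say that they \emph{converge universally}, for functions in given classes, if the following holds. For each system $X_1$ and each $f_1$ there is a set of full measure such that, for each $x_1$ in it, each system $X_2$ and each $f_2$, there is a set of full measure of points $x_2$, and so on up to $x_k$, for which \eqref{avg} converges as $N\to\infty$. Thus each exceptional set is fixed before the later systems and functions are chosen.

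The case $k=1$ is Birkhoff's theorem, and the case $k=2$ is Bourgain's Return Times Theorem \cite{BFKO}. The general case is due to Rudolph. See \cite{ZK1} for another proof and \cite{AP} for the history.

\begin{theorem}[Rudolph, \cite{Ru}]\label{rudolph}
For each $k$, the averages \eqref{avg} converge universally for bounded functions.
\end{theorem}

H\"older's inequality extends this to $f_i\in L^{p_i}$ with $\sum1/p_i\le1$. Some condition beyond integrability is necessary.

\begin{theorem}[Assani, Buczolich, Mauldin, \cite{ABM}]\label{abm}
Universal convergence fails for $k=2$ and $p_1=p_2=1$.
\end{theorem}

For two functions, time-frequency analysis reaches beyond duality.

\begin{theorem}[Demeter, Lacey, Tao, Thiele, \cite{DLTT}]
Universal convergence holds for $k=2$, $p_1>1$ and $p_2\ge2$.
\end{theorem}

Demeter \cite{De} enlarged this range to $p_1,p_2>1$ with $1/p_1+1/p_2<3/2$, using the variational Carleson theorem \cite{OSTTW}. The analogous threshold for the bilinear maximal function and the bilinear Hilbert transform has been passed very recently \cite{BM}, \cite{BH}. These results lead to the following question.

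\begin{question}\label{quest}
Do the averages \eqref{avg} converge universally for every $k$ and all $p_1,\dots,p_k>1$?
\end{question}

The method of \cite{DLTT} regards the orbit of $f_1$ as a Fourier multiplier acting on $f_2$. With more terms, the freedom to choose each function after the preceding points brings in polynomial phases of degree $k-1$ and general nilsequences. Zorin-Kranich \cite[Section 1.3]{ZK2} raises the problem of treating the multiple term theorem analytically, and notes that the available techniques seem unlikely to apply.

We answer Question \ref{quest} affirmatively, with only a power of a logarithm separating the result from the counterexample in Theorem \ref{abm}. The precise statements are in Section \ref{sec:main}.

\section{Notation and terminology}

Intervals consist of integers, $[N]=\{0,\dots,N-1\}$, and $I_j(x)$ is the dyadic interval of length $2^j$ containing $x$. We write $\E$ for an average over a finite set and $\EE$ for an expectation. The norms $L^t(I)$ are normalized, and $e(\theta)=e^{2\pi i\theta}$. For $p\ge2$, $\poly(p)$ stands for $p^C$ with a suitable constant $C$. A \emph{process} is a stationary random sequence $(g(n))_{n\in\Z}$, with values in $[0,1]$ unless we say otherwise. We put $\EE g=\EE g(0)$.

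We use the conventions of \cite{GT}, \cite{Le} for filtered nilmanifolds $G/\Gamma$, and write $G_{(r)}$ for the lower central series. An \emph{orbit} is a sequence $g(v)\Gamma$, $v\in\Z^\ell$, with $g$ polynomial. It has \emph{complexity} at most $p$ if $\dim G\le p$ and the Mal'cev basis is $e^p$-rational. A \emph{nilsequence} $F(g(v)\Gamma)$ has complexity at most $p$ if in addition $\|F\|_{\rm Lip}\le e^p$. It is a \emph{niltest} if $0\le F\le1$. A \emph{mixture} of complexity at most $p$ is a finite sum $\sum c_aT_a$, where the $T_a$ are niltests of complexity at most $p$, $c_a\ge0$ and $\sum c_a\le e^p$. The step of a niltest is that of $G$. By convention, a niltest of step $0$ on $[m]$ is a Lipschitz function of $(n/q,n/4m)\bmod1$, with $q\le e^p$.

A complexity bound always comes with a bound on the degree, which we do not display. When a statement produces objects of complexity $\poly(p)$ from objects of complexity $p$, the exponent and the new degree depend only on the old degree and on $\ell$. In the two inductions of unbounded length we will check that the degree stays fixed.

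We use the following standard facts, with bounds as in \cite[Appendices A and B]{Le} and \cite[Appendix B]{LSS}.
\begin{enumerate}
\item[(N1)] The following operations give complexity $\poly(p)$: multiplying $\poly(p)$ nilmanifolds, passing to rational subgroups or quotients of height $e^p$, and passing to sublattices of index at most $e^p$. Such a sublattice contains the group $\Gamma(q)$ generated by the $q$-th powers, for some $q\le e^{\poly(p)}$. Lipschitz functions extend from rational subnilmanifolds with loss $e^{\poly(p)}$. Affine substitutions in $v$ cost nothing.
\item[(N2)] There is a partition of unity on $G/\Gamma$ of mesh $e^{-p}$, with cardinality and Lipschitz norms $e^{\poly(p)}$. Fej\'er summation along a rational central subgroup approximates $F$ uniformly within $e^{-p}$ by $e^{\poly(p)}$ vertical characters, with frequencies of size $e^{\poly(p)}$.
\item[(N3)] Suppose that horizontal characters $\eta_i$ of size $e^p$ satisfy $\|\eta_i\circ g\|_{C^\infty(B)}\le e^p$ on a box $B$. Then $g=\sigma g'\gamma$, where $g'$ takes values in their joint kernel, $\sigma$ is smooth on $B$, and $\gamma$ is rational and hence periodic modulo $\Gamma$. All parameters are $e^{\poly(p)}$.
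\end{enumerate}

We also need two deep results.

\begin{theorem}[Leng, \cite{Le}]\label{leng}
Let $F(g(v)\Gamma)$ have complexity $p$ and step $r$, and let $F$ have $G_{(r)}$-frequency $\xi$ of size at most $e^p$. Suppose that its mean on a box $B$ with sides at least $e^{\poly(p)}$ has modulus at least $e^{-p}$. Then there are horizontal characters $\eta_i$, with sizes and norms $\|\eta_i\circ g\|_{C^\infty(B)}$ at most $e^{\poly(p)}$, whose joint kernel $G'$ satisfies $\xi(G'_{(r)})=0$.
\end{theorem}

\begin{theorem}[Leng, Sah, Sawhney, \cite{LSS}]\label{lss}
If $|u|\le1$ and $\|u\|_{U^{s+1}[N]}\ge e^{-p}$, then $u$ has correlation at least $e^{-\poly(p)}$ with a nilsequence of degree $s$ and complexity $\poly(p)$. Conversely, correlation $e^{-p}$ with a nilsequence of degree $s$ and complexity $p$ implies $\|u\|_{U^{s+1}[N]}\ge e^{-\poly(p)}$.
\end{theorem}

The next lemma is a simple form of a construction of Manners \cite{Ma}.

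\begin{lemma}\label{periodic}
Let $F(g(n)\Gamma)$ have complexity $p$, let $\chi$ be $e^p$-Lipschitz and supported in $[\frac1{10},\frac9{10}]$, and let $W\equiv1\pmod N$. Then the $N$-periodic extension of $\chi(n/N)F(g(n)\Gamma)$, $n\in[N]$, is a nilsequence of complexity $\poly(p)$. Its orbit has the form $h\,a^{Wn/N}\Lambda$, with $a$ in the lattice $\Lambda$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the group of polynomial maps $\R\to G$. Take the nilpotent group $\mathcal P\rtimes\R$, in which $(h,0)(1,\theta)=(1,\theta)(h(\cdot+\theta),0)$, and the lattice $\Lambda=\{h:h(\Z)\subseteq\Gamma\}\rtimes\Z$. Evaluate the function $(1,\theta)(h,0)\Lambda\mapsto\chi(\theta)F(h(0)\Gamma)$, $0\le\theta<1$, along $(g(N\,\cdot),0)(1,Wn/N)\Lambda$.
\end{proof}

\section{Main results and high-level overview of the proof}\label{sec:main}

Let $\|\cdot\|_A$ be the Luxemburg norm of the Orlicz space $L\log^AL$.

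\begin{theorem}\label{main}
For each $k$ there is $A_k$ such that the averages \eqref{avg} converge universally for $f_1,\dots,f_k\in L\log^{A_k}L$. In particular they converge universally for $f_i\in L^{p_i}$, whenever $p_1,\dots,p_k>1$.
\end{theorem}

This will follow from Theorem \ref{rudolph} and a maximal inequality. For a sequence $w$ put
$$\rho_0(w)=\sup_{j\ge0}2^{-j}\sum_{|n|<2^j}|w(n)|,\qquad
\rho_l(w)=\sup_{X}\sup_{\|f\|_{A_k}\le1}\int_X\rho_{l-1}\big((w(n)f(\tau^nx))_n\big)\,dx,$$
where $X$ ranges over all systems.

\begin{theorem}\label{maximal}
For each system $X$ and each $f\in L\log^{A_k}L(X)$,
$$\int_X\rho_{k-1}\big((f(\tau^nx))_n\big)\,dx\lesssim_k\|f\|_{A_k}.$$
\end{theorem}

\begin{remark}
By Theorem \ref{abm} one cannot take $A_k=0$ when $k\ge2$. We do not compute $A_k$. The proof uses positivity, and does not cover the Hilbert series considered in \cite{DLTT}.
\end{remark}

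Both theorems rest on a finite estimate. Fix $L\ge0$. For a family $w=(w_j)_{0\le j\le L}$ of nonnegative finitely supported sequences, and for $d\ge2$, define
\begin{equation}\label{defR}
R_0^d(w)=\max_{j\le L}\sum_nw_j(n),\qquad
R_l^d(w)=\sup_g\frac{\EE R_{l-1}^d(wg)}{\EE g+e^{-d}},
\end{equation}
where $g$ ranges over all processes. These functionals are sublinear and monotone in $w$, and they increase with $d$. We identify a single sequence $w$ with the family $(2^{-j}w1_{|n|<2^j})_{j\le L}$, and then write $\M w=R_0^d(w)$.

\begin{theorem}\label{finite}
For each $l$ and $s$ there is $A$ such that
$$R_l^d(\Psi)\le d^A(\M\Psi+e^{-d})$$
for all $L$, all $d\ge2$ and all niltests $\Psi$ of degree $s$ and complexity at most $d$.
\end{theorem}

We denote by $K_l(d)$ the best constant that can replace $d^A$, for given $L$ and $s$. Only $\Psi=1$ is needed for Theorem \ref{maximal}, but general $\Psi$ allows an induction on $l$. The case $l=1$ is proved in Section \ref{sec:one}. In the inductive step (Section \ref{sec:last}) we construct a sum of mixtures that has nearly the same mass as the first process and dominates it when tested against mixtures. We then substitute this sum for the process and absorb it into $\Psi$.

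At a single scale the substitution is justified by a comparison principle: domination survives multiplication by a process, except with very small probability. We take this idea from the shift comparison theorem in OpenAI's work on arithmetic progressions \cite{OAI}. We also follow the plan of its proof, which combines the Kelley--Meka method in degree one with Theorems \ref{leng} and \ref{lss} in higher degree. We need a version in which the approximating mixtures are pointwise bounded, and a companion for sampling along random progressions. Both are proved in Sections \ref{sec:orbits}--\ref{sec:compare}, and no result of \cite{OAI} is used.

The main difficulty is that a union bound over the scales costs a power of $\log L$. Section \ref{sec:all} removes this loss. Domination can be checked on a sample of size $D=e^{\poly(d)}$. The indicators of the possible sample patterns are again niltests and processes, so the chance of a failure at some scale is controlled by the inequality being proved, with $D$ in place of $d$. Roughly,
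$$K_{l+1}(d)\le\poly\big(d+\log K_{l+1}(D)\big),$$
and a downward induction on $d$ gives a bound independent of $L$. The scale at which one samples varies from point to point, which would still cost a power of $\log\log L$. A second downward induction removes this too.

\section{The approximation argument}

We deduce Theorems \ref{maximal} and \ref{main} from Theorem \ref{finite}. Let $A$ be the exponent for $l=k$, $s=1$, and put $A_k=A+2$.

Let $\rho_l^L$ be defined like $\rho_l$, with $j\le L$. It is a seminorm in finitely many coordinates, and $\rho_l^L\uparrow\rho_l$ by monotone convergence. In particular $\rho_l$ is measurable. If $\|f\|_{A_k}\le1$, splitting according to size gives $|f(\tau^nx)|=\sum_{a\ge1}e^ag_a(n)$, where the $g_a$ are processes with $e^a(\EE g_a+e^{-2a})\lesssim a^{-A-2}$. By induction on $l$,
$$\rho_l^L(w)\lesssim\sum_{a_1,\dots,a_l\ge1}(a_1\cdots a_l)^{-A-2}R_l^{2\max a_i}(|w|).$$
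For $w=1$ and $l=k$ the series is bounded independently of $L$, by Theorem \ref{finite}. Hence $\rho_k(1)<\infty$, which is Theorem \ref{maximal}. It follows that $\rho_l(w)<\infty$ for bounded $w$ and $l\le k$.

Let $\mathcal G_0$ be the space of sequences with convergent Ces\`aro means. Let $\mathcal G_l$ consist of the $w$ such that $(w(n)f(\tau^nx))_n\in\mathcal G_{l-1}$ almost everywhere, for each system and each $f\in L\log^{A_k}L$. Define $\mathcal G_l^\infty$ in the same way, using only bounded sequences and functions.

Each $\mathcal G_l$ is closed with respect to $\rho_l$. Indeed, if $\rho_l(w-w_i)\to0$ and $f$ is given, then along a subsequence $\rho_{l-1}((w-w_i)f(\tau^\cdot x))\to0$ almost everywhere, and we apply induction. Next, $\mathcal G_l^\infty\subseteq\mathcal G_l$ for $l\le k$. To see this, take $w\in\mathcal G_l^\infty$ and bounded $f_i\to f$ in norm. Then
$$\int\rho_{l-1}\big(w\,(f-f_i)(\tau^\cdot x)\big)\,dx\le\rho_l(w)\|f-f_i\|_{A_k}\to0,$$
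and the claim follows by induction and closedness. Theorem \ref{rudolph} says that $1\in\mathcal G_k^\infty$. So $1\in\mathcal G_k$, which is Theorem \ref{main}.

\section{Polynomial orbits across scales}\label{sec:orbits}

We iterate Theorem \ref{leng} as in \cite[Section 5]{LSS}, but at all scales together. A \emph{range} is a set of consecutive indices.

\begin{lemma}\label{factor}
Let $g(v)\Gamma$ be an orbit of complexity $p$, let $r\ge1$, and let $(B_j)$ be a finite increasing sequence of boxes centered at $0$, with sides at least $e^{\poly(p)}$. The indices can be split into $\poly(p)$ ranges, each with the following property.

There are connected rational subgroups $N\lhd G'\le G$ with $G'_{(r)}\subseteq N\subseteq G_{(r)}$, and a factorization $g=\sigma g'\gamma$ with $g'$ in $G'$, $\sigma$ smooth on the largest box of the range, and $\gamma$ rational. All parameters are $e^{\poly(p)}$. Let $F^\flat(v)$ be the mean of $F(\sigma(v)\,\cdot)$ on the closed orbit $Ng'(v)\gamma(v)\Gamma$. Then for $\|F\|_{\rm Lip}\le e^p$ and $j$ in the range,
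\begin{equation}\label{flat}
\big|\E_{v\in B_j}\big(F(g(v)\Gamma)-F^\flat(v)\big)e(\theta\cdot v)\big|\le e^{-p}
\end{equation}
whenever $|\theta\cdot v|\le e^p$ on $B_j$. If $r\ge2$, or if $G$ is abelian and $g$ has no linear terms, \eqref{flat} holds for all $\theta$.
\end{lemma}

\begin{proof}
We first record the form of $F^\flat$. Choose a lattice $\Gamma'$ of $G'$ contained in all the groups $\gamma(v)\Gamma\gamma(v)^{-1}$. Let $q$ be a period of $\gamma\Gamma$, let $N_i$ be the sides of the largest box, and put $\lambda(v)=(v_i/q,v_i/4N_i)_i\bmod1$. Then on this box
\begin{equation}\label{form}
F^\flat(v)=\bar F\big(\lambda(v),g'(v)N\Gamma'\big),
\end{equation}
a nilsequence of complexity $\poly(p)$.

We use downward induction on $r$. For $r$ larger than the step there is nothing to prove. Take a range and a factorization for $r+1$, with error $e^{-2p}$. Expand $\bar F$ in a Fourier series in $\lambda$ and along the central subgroup $(G'/N)_{(r)}$. Up to a uniform error $e^{-2p}$, this writes $F^\flat(v)e(\theta\cdot v)$ as a sum of at most $e^{P}$ terms $e(\theta'\cdot v)F_\xi(g'(v)N\Gamma')$, where $P=\poly(p)$ and $F_\xi$ has frequency $\xi$.

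Let $\mathcal V_j$ be the span of the horizontal characters $\eta$ of $G'/N$ whose size and norm $\|\eta\circ g'\|_{C^\infty(B_j)}$ are at most $e^{\poly(P)}$. These spaces decrease with $j$, so they are constant on each of at most $p+1$ subranges. On a subrange let $G''\supseteq N$ be their joint kernel. Factor $g'=\sigma'g''\gamma'$ by (N3) on the largest box.

Suppose that one of the terms has mean at least $e^{-P-2p}$ in modulus on some $B_j$ in the subrange. We claim that $\xi$ vanishes on $G''_{(r)}$. If $r\ge2$, apply Theorem \ref{leng} to the orbit $(g'N,\theta'\cdot v)$ in $G'/N\times\R$, obtaining characters $(\eta_i,k_i)$. If all $k_i$ vanish, then $\eta_i\in\mathcal V_j$. If $k_1\ne0$, then $k_1\eta_i-k_i\eta_1\in\mathcal V_j$. In both cases the projection of the joint kernel contains $G''/N$, which proves the claim. If $r=1$, the theorem shows that a multiple of $\xi\circ g'+\theta'\cdot v$ has small smoothness norm. Either $\theta'$ is a rational plus a small vector, or $g'$ has no linear terms. In both cases $\xi\in\mathcal V_j$.

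We may therefore delete the terms whose frequency is nontrivial on $G''_{(r)}$. This amounts to averaging over that group. The new data are $G''$, $NG''_{(r)}$ and $g=(\sigma\sigma')g''(\gamma'\gamma)$.
\end{proof}

The first consequence says that local averages of a nilsequence change at only a few scales, and that these scales do not depend on the location.

\begin{corollary}\label{few}
Let $\zeta(n,v)$ be an orbit on $\Z\times\Z^\ell$ of complexity $p$, and let $|I|\ge2^L$. There is a set $\Sc\ni0$ of $\poly(p)$ integers with the following property. If $\Phi(z,x)$ has Lipschitz norm at most $e^p$ and vanishes for $|z|_\infty>10$, then $X_j(n)=2^{-j\ell}\sum_v\Phi(2^{-j}v,\zeta(n,v))$ satisfies
$$\sum_{j\le L,\ j\notin\Sc}\|X_j-X_{j-1}\|_{L^2(I)}\le e^{-p}.$$
\end{corollary}
\begin{proof}
We show that, for each $P\ge p$, $\|X_j-X_{j-1}\|_2\le e^{-P}$ outside a set of $\poly(P)$ indices independent of $\Phi$. Summing over $P=2^iCp$, $i\ge0$, then gives the corollary.

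The difference $X_j-X_{j-1}$ has the same form as $X_j$, with $\Phi_1(z,x)=\Phi(z,x)-2^\ell\Phi(2z,x)$. Note that $\int\Phi_1(z,x)\,dz=0$ for every $x$. The squared norm is a constant multiple of an average over a box of triples $(n,v,v')$. Expand in a Fourier series in $(z,z')$, and apply Lemma \ref{factor} with $r=1$ and accuracy $e^{-\poly(P)}$ to $(\zeta(n,v),\zeta(n,v'))$.

As $N=G'$, the resulting function depends only on $(z,z')$, on $\sigma$, and on residues modulo $q$. If $j$ is at distance $\poly(P)$ from $0$ and from the top of its range, we may replace $\sigma(n,v,v')$ by $\sigma(n,0,0)$. On each residue class we are left with a Riemann sum for an integral that vanishes.
\end{proof}

\begin{corollary}\label{kron}
Let $\Psi$ be a niltest of complexity $p$. All but $\poly(p)$ of the $j\le L$ can be split into $\poly(p)$ ranges with the following property. For each range there is a niltest $\beta(n)=F(n\alpha)$ on a torus, of complexity $\poly(p)$, such that
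$$\sup_\theta\big|\E_{|n|<2^j}(\Psi-\beta)(n)e(\theta n)\big|\le e^{-p}\quad\text{for all $j$ in the range.}$$
\end{corollary}
\begin{proof}
Lemma \ref{factor} with $r=2$ replaces $\Psi$ by $\bar F(\lambda(n),n\alpha'+\omega(n))$, where $\omega$ is a polynomial orbit on a torus with no linear term. Expand in a Fourier series in $(\lambda(n),n\alpha')$, and apply the lemma with $r=1$ to $\omega$. The result is a function of linear orbits. Both replacements are averages, so the values stay in $[0,1]$.
\end{proof}

The last consequence lowers the step of a niltest, at the price of using a few orbits from a prescribed list.

\begin{lemma}\label{descent}
Let $T$ be a niltest of step at most $r$, where $r\ge1$, and let $\psi_a=F_a(g_a(n)\Gamma_a)$ be any family of nilsequences. Assume that all have complexity at most $P$, and let $m\ge e^{\poly(P)}$. Then there is a niltest $T^\flat$, of complexity no larger than that of $T$, with
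$$|\E_{[m]}(T-T^\flat)\psi_a|\le e^{-P}\quad\text{for all }a.$$
Moreover, there are a set $\mathcal A$ of at most $P$ indices and an integer $q\le e^{\poly(P)}$ with the following property. If $(\phi_c)$ is a partition of unity of mesh $e^{-\poly(P)}$ on $\prod_{a\in\mathcal A}G_a/\Gamma_a(q)$, evaluated along $(g_a(n))_{a\in\mathcal A}$, then
$$\Big|T^\flat-\sum_c\phi_cT_c\Big|\le e^{-P}\quad\text{on }[m],$$
for some niltests $T_c$ of step at most $r-1$ and complexity $\poly(P)$.
\end{lemma}
\begin{proof}
Write $T=F(g(n)\Gamma)$ and expand $F$ along $G_{(r)}$ by (N2). Call a frequency $\xi$ relevant if its component $F_\xi$ has correlation at least $e^{-\poly(P)}$ with some $\psi_a$. Let $Z\le G_{(r)}$ be the joint kernel of the relevant frequencies, and obtain $T^\flat$ by averaging $F$ over $Z$. Only irrelevant components are removed, which proves the first assertion.

Choose relevant frequencies $\xi_i$ forming a basis of their span, and let $\mathcal A$ consist of one partner $a_i$ for each. Write $G_*,\Gamma_*,g_*$ for the products over $\mathcal A$. Apply Lemma \ref{factor} to $(g,g_*)$ on the single interval $[m]$, with an error much smaller than the threshold for relevance. We get $(g,g_*)=\sigma g'\gamma$ and $N\lhd G'\le G\times G_*$. The group $N_0=N\cap(G\times1)$ lies in $G_{(r)}\times1$. If $\xi_i$ were nontrivial on it, then $(F_{\xi_i}\otimes F_{a_i})^\flat$ would vanish, contradicting relevance. So $N_0\subseteq Z\times1$.

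The map $G'\to G'/N\times G_*$ has kernel $N_0$. Since the averaged function is $N_0$-invariant, (N1) shows that $T^\flat(n)$ is a Lipschitz function of $\lambda(n)$ and of the images of $g'(n)$ in $G'/N$ and in $G_*$, modulo sublattices of index $e^{\poly(P)}$. The second image is $\sigma_*(n)^{-1}g_*(n)\gamma_*(n)^{-1}$. After enlarging the period in $\lambda$, it is a Lipschitz function of $\lambda(n)$ and $g_*(n)\Gamma_*(q)$, for a suitable $q$.

Freezing this last argument at a point in the support of $\phi_c$ gives $T_c$. It depends only on $\lambda$ and on an orbit in $G'/N$, so it has step at most $r-1$.
\end{proof}

\section{Convolutions and Bohr sets}\label{sec:conv}

In this section $G=\Z/N\Z$, convolutions are normalized, and $\mu_B=1_B/\E1_B$. The following is the degree one input to the comparison principle. Its form guarantees the pointwise bound $V\le a*\bar b$.

\begin{proposition}\label{base}
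Let $a,b,\bar b:G\to[0,1]$ with $b\le\bar b$, and let $p\ge2$, $0<\eps<1$. There is $\theta:G^2\to[0,1]$ such that each $\theta(\cdot,y)$ is a mixture of degree one and complexity $\poly(p/\eps)$, and $V(x)=\E_y\theta(x,y)a(y)\bar b(x-y)$ satisfies
$$\E\big(|a*b-V|-\eps\,a*b\big)_+\le e^{-p}.$$
\end{proposition}

We use sifting and positivity of moments from \cite{KM}, \cite{BS}, \cite{KLM}, and a decomposition into spread pieces in the spirit of \cite{AFKLM}. For regular Bohr sets see \cite[Section 4]{SS}. We need the following case of \cite[Theorem 5.4]{SS}.

\begin{theorem}[Schoen, Sisask]\label{ss}
Let $B$ be a regular Bohr set of rank $r$ and radius $\rho$, and let $0<\gamma<1$. Suppose that $|A_2+B|\le K|A_2|$ and $|A_1|\le|S|\le K|A_1|$. Then there is a regular sub-Bohr set $B'$, with $O(\gamma^{-2}\log^4(2K/\gamma))$ new frequencies and radius at least $\rho(\gamma/(2K(r+1)))^C$, such that translation by an element of $B'$ changes $\mu_{A_1}*\mu_{A_2}*1_S$ by at most $\gamma$ at each point.
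\end{theorem}

Put $\gamma=c\eps^8$ with $c$ small. By increasing $p$, we may assume that it is a large even integer with $p\ge1/\gamma$. Put $q=p^{40}$. For regular Bohr sets write $B'\prec B$ if $B'$ has the frequencies of $B$ and at most $q$ others, and the ratio of their radii lies in $[e^{-3q},e^{-q}]$. Write $B'\prec_jB$ if they are joined by between $1$ and $j$ such steps.

All ranks below are $\poly(p)$. By regularity, translation by boundedly many elements of the dilate $B_{e^{-q}}$ changes $\mu_B$ by at most $e^{-q/2}$ in $L^1$. We call subsets of this dilate \emph{narrow} in $B$. The resulting errors are negligible, because all other quantities that multiply them are at most $e^{O(p^8)}$.

\begin{lemma}\label{grid}
Let $X,Y,Z$ be regular, with $Z$ narrow in $X$ and $Y$. Let $0\le v\le e^{p^3}$ satisfy $v*\mu_{B'}\le1+\gamma$ for $B'=Y$ and for all $B'\prec Z$. Then $k(x,x')=\E_{y\in Y}v(x-y)v(x'-y)$ satisfies $\|k\|_{L^m(X^2)}\le1+20\gamma$ for all integers $p^4\le m\le p^5$.
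\end{lemma}
\begin{proof}
Otherwise there is $x_1$ with $\E_{z\in Z,x'\in X}k(x_1+z,x')^m\ge(1+19\gamma)^m$. Up to a negligible error $k(x_1+z,x')=f(x'-z)$, where $f(w)=\E_{y\in Y}v(x_1-y)v(w-y)$. Let $S=\{w\in X+Z:f(w)\ge1+10\gamma\}$. The pairs with $x'-z\notin S$ contribute at most $(1+11\gamma)^m$, which is less than a fraction $\gamma/2$ of the total.

Expand the $m$-th power and decompose the two products into level sets. This gives
$$k(x_1+z,x')^m=e^{2mp^3}\,\EE\,1_{A_1}(x')1_{A_2}(z)$$
for random sets $A_1\subseteq X$ and $A_2\subseteq Z$. The choices in which one of them has relative density below $e^{-3p^8}$ contribute at most $1/2$. So there is a choice with both densities above this value, for which a fraction $1-\gamma$ of the differences $x'-z$ lie in $S$.

If $|A_1|>|S|$, keep only the best $|S|$ points of $A_1$. Apply Theorem \ref{ss} to $-A_1,A_2,S$ and a narrow regular dilate of $Z$. It gives $B'\prec Z$ with $\max1_S*\mu_{B'}\ge1-2\gamma$. Hence $\max f*\mu_{B'}\ge(1-2\gamma)(1+10\gamma)$. But the hypothesis implies $f*\mu_{B'}\le(1+\gamma)^2$.
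\end{proof}

Say that $a:G\to[0,1]$ is \emph{$j$-spread} on a translate of $B$ if it is supported there, has mean $\alpha$ there, and $a*\mu_{B'}\le(1+\gamma)\alpha$ for all $B'\prec_jB$.

Let $\delta\ge e^{-p^3}$. Every $[0,1]$-valued function on a translate of $B$ is a sum of $e^{\poly(p)}$ pieces and a remainder of mean less than $\delta$, where each piece is $j$-spread, with mean at least $\delta$, on a translate of $B$ or of some $B'\prec_{jp^5}B$. Indeed, while the remainder has mean at least $\delta$, we pass repeatedly to translates on which its mean increases by the factor $1+\gamma$. This stops within $p^5$ steps, and we remove the restriction to the last translate.

\begin{lemma}\label{const}
Let $a$ be $p^6$-spread on $X$ with mean $\alpha\ge e^{-p^3/2}$. Let $Y\prec X$, let $b:G\to[0,1]$ be supported on $Y$ with mean at least $e^{-2p}$ there, and put $\nu=b/\E b$. There are $Z\prec_{\poly(p)}Y$ and $E\subseteq X$ with $|X\setminus E|\lesssim\sqrt\gamma|X|$ such that
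$$a*\nu=(1+O(\gamma^{1/8}))\alpha$$
at all but $O(e^{-p^3}|X|)$ points of $E+Z$.
\end{lemma}
\begin{proof}
Decompose $b$ into $3$-spread pieces $b_i$ on $y_i+Y_i$, with $\delta=e^{-p^3}$. Let $\pi_i=\E b_i/\E b$, and let $w_i$ be $b_i(y_i+\cdot)$ normalized to have mean $1$ on $Y_i$. Put
$$v=a/\alpha,\qquad r_i=v*\mu_{Y_i}\le1+\gamma,\qquad\Delta_i(x)=\E_{y\in Y_i}(v(x-y)-r_i(x))w_i(y).$$
Then $v*\nu(x)=\sum_i\pi_i(r_i+\Delta_i)(x-y_i)+O(\gamma)$. With $m=p^4$, we claim that
\begin{equation}\label{delta}
\|\Delta_i\|_{L^m(X)}\lesssim1,\qquad\|\Delta_i1_{r_i\ge1-\gamma^{1/4}}\|_{L^m(X)}\lesssim\gamma^{1/8}.
\end{equation}

Take $Z_i\prec Y_i$. For $z\in Z_i$, replacing $x$ by $x+z$ in $\Delta_i$ has the same effect, up to a negligible error, as replacing $w_i(y)$ by $w_i(y+z)$. Expand the $m$-th power and use Cauchy--Schwarz in the $m$ variables $y$. Lemma \ref{grid}, applied to $w_i$ with the sets $Z_i$ and $Y_i$, bounds one of the two factors. For each $X'\subseteq X$ we get, again up to a negligible error,
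$$\big(\E_{x\in X,z\in Z_i}1_{X'}(x)\Delta_i(x+z)^m\big)^{1/m}\lesssim\|U\|_{L^m(X^2)}^{1/2}.$$
Here $U(x,x')=1_{X'}(x)1_{X'}(x')(k(x,x')-r_i(x)r_i(x'))$, and $k$ is the kernel of Lemma \ref{grid} for $v$ and $Y_i$. Taking $X'=X$ gives the first bound in \eqref{delta}.

For the second, take $X'=\{r_i\ge1-2\gamma^{1/4}\}$. Then $|1+U|\le\max(1,k)+O(\gamma^{1/4})$. Since $U$ is a Gram kernel, all its moments are nonnegative. With $m'=\lceil m\gamma^{-1/4}\rceil$, Lemma \ref{grid} gives
$$(m'/m)^m\,\E U^m\le\E(1+U)^{m'}\le e^{O(m)}.$$
Thus $\|U\|_m\lesssim\gamma^{1/4}$, which proves \eqref{delta}.

The function $\rho(x)=\sum_i\pi_i(1+\gamma-r_i(x-y_i))$ takes values in $[0,2]$ and has mean $O(\gamma)$ on $X$. By Hoeffding's inequality there is an average $\tilde\rho$ of $p^6$ of its terms that differs from $\rho$ by $O(\gamma)$ outside a fraction $e^{-p^3}$ of $X$. Choose $Z$ narrow in the corresponding sets $Y_i$, and put $E=\{x\in X:\tilde\rho(x)\le\sqrt\gamma\}$.

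At a nonexceptional point of $E+Z$ we have $\rho\lesssim\sqrt\gamma$. Hence the indices with $r_i(x-y_i)<1-\gamma^{1/4}$ have total weight $O(\gamma^{1/4})$. By Cauchy--Schwarz, their terms $\Delta_i$ contribute $O(\gamma^{1/8})(\sum_i\pi_i\Delta_i(x-y_i)^2)^{1/2}$. The conclusion follows from \eqref{delta} and the inequalities of Minkowski and Markov.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
We may assume $\E a\ge e^{-p}$. A kernel $\kappa\ge0$ on $G^2$ has mass $\E\kappa$ and acts by $\kappa b(x)=\E_y\kappa(x,y)b(x-y)$. We will decompose the kernel $a(y)$ into kernels of two kinds.
\begin{itemize}
\item A \emph{cell} is a kernel $c1_{x_0+B}(x)a'(y)$, where $a'\le a$ is supported on a translate of some $B'\prec B$. Its density is the mean of $a'$ on that translate.
\item A \emph{finished kernel} has the form $c1_{x_1+Z}(x)a'(y)1_{t+Y}(x-y)$ and comes with a number $\theta_\kappa\in[0,1]$. Its error is $\E(|\kappa b-\theta_\kappa\kappa\bar b|-\eps\kappa b)_+$.
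\end{itemize}
We claim that a cell of density $\alpha\ge e^{-p^3/4}$ dominates a sum of finished kernels and of cells of density at least $e^{-4p}\alpha$. Relative to the mass of the original cell, the missing mass and the total error are $O(e^{-2p})$, and the new cells have mass $O(\sqrt\gamma)\le e^{-2}$.

Decompose $a'$ into $p^6$-spread pieces with $\delta=e^{-2p}\alpha$, and drop the remainder. Consider a piece $a''$, of mean $\alpha''$ on $y_0+X$. Choose $Y\prec X$ and insert $1=\E_t\mu_Y(x-y-t)$. The term indexed by $t$ vanishes unless $x\in y_0+t+X+Y$. Drop those $t$ for which this set is not contained in $x_0+B$, at a negligible loss. For the others the factor $1_{x_0+B}$ can be omitted.

If $b$ has mean less than $e^{-2p}$ on $t+Y$, the term is finished, with $Z=G$ and $\theta_\kappa=0$. Otherwise apply Lemma \ref{const}, after translation, to the restrictions of $b$ and of $\bar b$ to $t+Y$. Take a common $Z$, intersect the two sets $E$, and insert $1=\E_{x_1}\mu_Z(x-x_1)$. The terms with $x_1\in E$ are finished, with $\theta_\kappa$ equal to the ratio of the means of $b$ and $\bar b$ on $t+Y$. Their errors come only from the exceptional points of the lemma.

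The terms with $x_1\notin E$ have relative mass $O(\sqrt\gamma)$, because $a''*\mu_Y\le(1+\gamma)\alpha''$. Insert in them $1=\E_{y_1}\mu_{Z'}(y-y_1)$, where $Z'\prec Z$. Keep the pairs for which $x_1-y_1+Z+Z'\subseteq t+Y$ and $a''$ has mean at least $e^{-2p}\alpha''$ on $y_1+Z'$. These terms are cells, and the others have relative mass $O(e^{-2p})$. This proves the claim.

Start from $a(y)$, with Bohr sets of rank zero, and iterate $p$ times. Put $\theta(x,y)=\sum\theta_\kappa\kappa(x,y)/a(y)$, summed over the finished kernels. Then $0\le\theta\le1$, and the required estimate holds with $O(pe^{-2p})$ on the right. For fixed $y$, $\theta$ is a positive combination of products of two indicators of translated regular Bohr sets, with coefficient sum $e^{\poly(p)}$. Replace each indicator by a Lipschitz minorant that equals $1$ on its $(1-e^{-\poly(p)})$-dilate.
\end{proof}

\section{Comparison under shifts and under sampling}\label{sec:compare}

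\begin{proposition}\label{dual}
Let $p\ge2$ and $0<\eps<1$. All niltests in the hypotheses have complexity at most $p$, and all coefficients $c$ lie in $[0,1]$.
\begin{enumerate}
\item[(i)] Let $g:\Z\to[0,1]$, let $S$ and $T_y$ be niltests, and put $\Theta(n)=\E_{y\in[H]}c_y(gS)(n+y)T_y(n)$. There is a mixture $V$ of complexity $\poly(p/\eps)$ with
$$V(n)\le\E_yc_yS(n+y)\ \text{ on }[H],\qquad\E_{[H]}(|\Theta-V|-\eps\Theta)_+\le e^{-p}.$$
\item[(ii)] Let $m\ge e^{\poly(p)}$, and let $N$ have no prime factor up to $m$. Given niltests $T_{x,h}$ for $x,h\in\Z/N\Z$, define $\Theta$ on $\Z/N\Z$ by
$$\E\,u\Theta=\E_{x,h}c_{x,h}\E_{i\in[m]}u(x+hi)T_{x,h}(i)\quad\text{for all }u.$$
There is a mixture $V$ of complexity $\poly(p)$ with $V\le\E c$ on $[N]$ and $\E_{[N]}|\Theta-V|\le e^{-p}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every $[0,1]$-valued function on $[H]$ is a niltest of complexity $O(\log2H)$. So in (i) we may assume $H\ge e^{\poly(p)}$. We induct on the step $r$ of the tests $T$.

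\emph{Step zero.} Group the tests according to their period $q$, and take a partition of unity on the two-torus. Within a group each test is then, up to a small uniform error, a combination of fixed niltests $\phi_c$ with coefficients in $[0,1]$, where $\sum\phi_c=1$.

In (i), apply Proposition \ref{base} in $\Z/3H\Z$ for each group and each $c$, with $b=gS1_{[2H]}$ and $\bar b=S1_{[2H]}$. Multiply the resulting mixtures by $\phi_c$ and add. In (ii) the points $x+hi$ are pairwise independent, so for $|u|\le1$,
$$\E_{x,h}\big|\E_i(u(x+hi)-\E u)\phi_c(i)\big|^2\le1/m.$$
Thus the constant $V=\E\Theta$ works.

\emph{Reduction to a list.} Now let $r\ge1$. Define a seminorm by
$$\nu(u)=\sup_{|b|\le1}\E_y\sup_T|\E_nu(n)b(n+y)T(n)|\quad\text{or}\quad\nu(u)=\E_{x,h}\sup_T|\E_iu(x+hi)T(i)|$$
in the two cases, where $T$ ranges over the niltests of complexity $p$. Clearly $\nu(u)\le\|u\|_1$. We claim that if $|u|\le1$ and $\nu(u)\ge e^{-\poly(p)}$, then $u$ has correlation $e^{-\poly(p)}$ with a nilsequence of complexity $\poly(p)$.

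By Theorem \ref{lss} it suffices to find a large Gowers norm of $u$. Let $s$ be the degree of $T$. In (i), the converse part of that theorem shows that $\|u\,b(\cdot+y)\|_{U^{s+1}}$ is large on average. Cauchy--Schwarz then shows that $\|u\|_{U^{s+2}}$ is large. In (ii), $\|u(x+h\,\cdot)\|_{U^{s+1}[m]}$ is large on average. All but a fraction $O(1/m)$ of the cubes in $[m]$ have distinct vertices, and their differences are invertible modulo $N$. The generalized von Neumann inequality gives a large norm $U^{2^{s+1}}(\Z/N\Z)$. Here we localize to a short arc before applying Theorem \ref{lss}, and then use Lemma \ref{periodic} with $W$ divisible by $m!$. The orbit obtained remains $N$-periodic when its lattice $\Lambda$ is replaced by $\Lambda(q)$, for any $q\le m$.

The Hahn--Banach argument of \cite{Go} now gives, for $|u|\le1$ and $\tau=e^{-\poly(p)}$,
\begin{equation}\label{list}
u=\sum_{a\le e^{\poly(p)}}\psi_a+u',\qquad\nu(u')\le2\tau,
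\end{equation}
with such nilsequences $\psi_a$. Indeed, suppose that $u$ is not within $\nu$-distance $\tau$ of $e^{\poly(p)}$ times their symmetric convex hull. Then there is $\psi$ with $\E u\psi\ge1$ and $|\E v\psi|\le\nu(v)/\tau$ for all $v$, and with very small correlation with all these nilsequences. Hence $\|\psi\|_\infty\le1/\tau$ and $\nu(\psi)\ge\tau\|\psi\|_2^2\ge\tau$, which contradicts the claim. Random sampling reduces the number of terms. In case (i), the function $b$ has a decomposition of the same kind, with the roles of $u$ and $b$ exchanged in $\nu$.

\emph{Lowering the step.} The mixtures that have the stated complexity and satisfy the stated pointwise bound form a convex set. By the minimax theorem, it suffices to find for each real $|u|\le1$ such a mixture with
\begin{equation}\label{minimax}
\E\,u(\Theta-V)\le\eps\,\E|u|\Theta+e^{-2p},
\end{equation}
where $\eps=0$ in (ii).

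In (ii), apply \eqref{list} to $u$. For each $(x,h)$, apply Lemma \ref{descent} to $T_{x,h}$ and the sequences $\psi_a(x+hi)$, with a large $P=\poly(p)$. Since $T^\flat$ still has complexity $p$, replacing $T$ by $\sum\phi_cT_c$ changes $\E u\Theta$ by $O(\tau)$.

Group the pairs $(x,h)$ according to $(\mathcal A,q)$. There are $e^{\poly(p)}$ groups. Within a group, the $\phi_c$ are fixed $N$-periodic niltests evaluated at $x+hi$. So the modified $\Theta$ is a sum, over the groups and over $c$, of $\phi_c(n)$ times a function of the original form with tests of step $r-1$. Apply the inductive hypothesis to each term, with accuracy $e^{-\poly(p)}$. As $\sum_c\phi_c=1$, the pointwise bounds add up to $\E c$.

In (i), apply \eqref{list} to $u$ and to $|u|$. Then apply it with a smaller $\tau$ to $gS$, obtaining a list $(\psi'_b)$. Use Lemma \ref{descent} for $T_y$ and the sequences $\psi_a(n)\psi_b'(n+y)$, with a product partition of unity $\phi_c(n)\phi'_{c'}(n+y)$. Both $\E u\Theta$ and $\E|u|\Theta$ change by $O(\tau)$. Group the $y$ as before, and apply the inductive hypothesis with $S\phi'_{c'}$ in place of $S$. The pointwise bounds again add up correctly, and \eqref{minimax} follows.
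\end{proof}

We now introduce the one-sided quantity that measures domination. It depends on a parameter $t\ge2$, which we do not display:
$$[u]_{Q,I}=\sup\big\{\E_IuV:\ V\text{ a mixture of complexity at most }Q,\ \|V\|_{L^t(I)}\le1\big\}.$$
It is nonnegative, sublinear and monotone in $u$, and it decreases as $t$ grows. Also $\E_Iu\le[u]_{Q,I}\le\|u\|_\infty$. For bounded $u$, altering a test by a cutoff on a fraction $e^{-2t}$ of $I$ changes $\E_IuV$ by $O(e^{-t})$.

\begin{corollary}[Shifts]\label{shift}
Let $0\le f,F\lesssim1$ on $I$, let $0<\eps\le1$, and let $g$ be a process. With $Q'=\poly(Qpt/\eps)$, the inequality
$$[(f-(1+\eps)F)g]_{Q,I}\lesssim[f-F]_{Q',I}+e^{-t}$$
holds with probability at least $1-e^{-p}$.
\end{corollary}
\begin{proof}
Take $I=[H]$. If the assertion fails, stationarity gives a sample path for which the inequality fails for $g(\cdot+y)$ whenever $y$ lies in a set $E\subseteq[H]$ of density at least $e^{-p}$. Choose witnesses $V_y$, and put $\Theta(n)=\E_{y\in E}g(n+y)V_y(n)$. Then $\|\Theta\|_t\le1$.

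Each $V_y$ is $e^Q$ times an average of niltests. Apply Proposition \ref{dual}(i) to each choice of these niltests, and average. We obtain a mixture $V\le e^Q$ of complexity $Q'$ with $\E(|\Theta-V|-\frac\eps3\Theta)_+\le e^{-Qt-t}$. It follows that $\|V\|_t\le3$ and
$$\E(f-(1+\eps)F)\Theta\le(1-\eps/3)^{-1}\E(f-F)V+O(e^{-t})\lesssim[f-F]_{Q',I}+e^{-t}.$$
This is a contradiction if the implicit constant in the statement is large enough.
\end{proof}

\begin{corollary}[Sampling]\label{sample}
Given $Q$ and $t$, there are $m=e^{\poly(Qt)}$, $Q'=\poly(Qt)$ and $\varphi:\R^m\to[0,\infty)$, with $\varphi(0)=0$ and $\varphi$ $1$-Lipschitz for the supremum norm, such that the following holds. Let $4H\le N\le8H$, where $N$ is prime or has no prime factor up to $m$. Let $a_i\in[N]$ be the residue of $x+hi$, with $x,h$ uniform in $[N]$. If $|u|\lesssim1$ is supported on $[H]$, and $u(a)=(u(a_i))_{i\in[m]}$, then
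$$[u]_{Q,[H]}\lesssim\EE\varphi(u(a))+e^{-t},\qquad\EE\varphi(u(a))\lesssim[u]_{Q',[H]}+e^{-t}.$$
\end{corollary}
\begin{proof}
Take $\varphi=[\,\cdot\,]_{Q_1,[m]}$ with $Q_1=\poly(Qt)$. After a cutoff and a translation, Lemma \ref{periodic} turns a test on $[H]$ into an $N$-periodic mixture $V$ of complexity $Q_1$. The random variable $Y=\|V(x+h\,\cdot)\|_{L^t([m])}$ satisfies $\EE Y^t\le1$. Therefore
$$\E_{[N]}uV\le\EE\,Y\varphi(u(a))\le e\,\EE\varphi(u(a))+O(e^{-t}),$$
which proves the first inequality.

For the second, choose a nearly optimal test on each progression. These tests define a function $\Theta\le e^{Q_1}$ as in Proposition \ref{dual}(ii), and $\|\Theta\|_t\le1$ by Jensen's inequality. If $N\le m$, then $\Theta$ is itself a mixture of complexity $Q'$. Otherwise the proposition gives a mixture $V\le e^{Q_1}$ with $\|\Theta-V\|_1\le e^{-Q_1t-t}$, and hence $\|V\|_t\le2$.
\end{proof}

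\section{The maximal inequality for one process}\label{sec:one}

\begin{proposition}\label{one}
Theorem \ref{finite} holds for $l=1$.
\end{proposition}
\begin{proof}
It suffices to prove $\EE\M(\Psi g)\le\poly(d)(\M\Psi\cdot\EE g+e^{-2d})$. Each single scale contributes at most $\M\Psi\cdot\EE g$. We apply Corollary \ref{kron} with $p=20d$, and may then restrict to the $j$ for which $j$ and $j+2$ lie in one fixed range.

Let $\chi$ be the trapezoid equal to $1$ on $[-1,1]$ and supported on $[-2,2]$. Put $u_j(n)=2^{-j}\chi(2^{-j}n)(\Psi-\beta)(n)$, so that $\|\hat u_j\|_\infty\lesssim e^{-20d}$. The average at scale $j$ is at most
\begin{equation}\label{two}
\Big|\sum_nu_j(n)g(n)\Big|+2^{-j}\sum_{|n|<2^{j+1}}\beta(n)g(n).
\end{equation}

\emph{The first term.} For $j'\le j$ let $X_{j,j'}(h)=2^j\sum_nu_{j'}(n)u_j(n+h)$, a bounded function on $|h|\le2^{j+2}$. By Plancherel's theorem its $L^2$ norm is $O(e^{-20d})$. For fixed $j$, Corollary \ref{few} shows that $\max_{j'}|X_{j,j'}|$ has $L^2$ norm at most $\poly(d)e^{-20d}$. So its $L^4$ norm is at most $\poly(d)e^{-10d}$.

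Consider a linearized operator $Tf(y)=\sum_nu_{j(y)}(n)f(y+n)$ on $\ell^2(\Z)$. When $j(y')\le j(y)$, the kernel of $TT^*$ is $2^{-j(y)}X_{j(y),j(y')}(y'-y)$. By symmetry and H\"older's inequality,
$$\langle TT^*f,f\rangle\le\poly(d)e^{-10d}\big\langle(M|f|^{4/3})^{3/4},|f|\big\rangle,$$
where $M$ is the Hardy--Littlewood operator. Hence $\|T\|\le\poly(d)e^{-5d}$. By transference this bounds the expected maximum of the first term in \eqref{two}.

\emph{The second term.} Put $\lambda=C(\M\Psi+e^{-2d})$. In a translate of the dyadic grid, call an interval $J$ admissible if $|J|\le2^L$ and $\E_J\beta\le\lambda$. Define
$$\Phi_j(x)=\EE\max\{\E_J\beta g:\ J\ni x\text{ admissible},\ |J|\ge2^j\},$$
with $\max\emptyset=0$. As $j$ decreases, this is an increasing adapted sequence. Integrate Doob's weak type inequality between the heights $e^{-2d}$ and $1$ on each maximal admissible subinterval of $J$. For $|J|=2^j$ this gives
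$$\E_J(\Phi_0-\Phi_{j+1})\le\kappa:=e^{-2d}+2d\lambda\,\EE g.$$
For an increasing adapted sequence, such a bound implies $\E_J\Phi_0^n\le n!\kappa^n$ on intervals of length $2^L$; this is Garsia's energy inequality \cite{Ga}. So the mean $\bar\Phi$ of $\Phi_0$ over all translates of the grid satisfies $\E_{|x|<2^L}e^{\bar\Phi(x)/2\kappa}\lesssim1$.

Recall that $\beta(n)=F(n\alpha)$. By the pigeonhole principle, a fraction $e^{-\poly(d)}$ of these $x$ have $x\alpha$ so close to $0$ that $|\beta(x+n)-\beta(n)|\le e^{-2d}$ for all $n$. One of them has $\bar\Phi(x)\le\poly(d)\kappa$. For this $x$, the interval $I_{j+2}(x)$ is admissible in every grid. If $|n|<2^{j+1}$, it contains $x+n$ in at least half of the grids. By stationarity, the expected maximum of the second term in \eqref{two} is $O(\bar\Phi(x)+e^{-2d})$.
\end{proof}

\section{Comparison at all scales at once}\label{sec:all}

Fix $l\ge1$, $s$, $L$, $d\ge2$ and $A\ge2$. Throughout this section we assume that, for niltests of degree $s$,
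\begin{equation}\label{hyp}
K_i(D)\le D^A\qquad\text{for }i\le l+1\text{ and }D\ge2d.
\end{equation}
All constants, including the exponents in $\poly$, depend only on $l$ and $s$. It is essential that they do not depend on $A$.

Let $\Psi$ be a niltest of degree $s$ and complexity $d$. Let $x$ be uniformly distributed in a dyadic interval $I$ with $|I|\le2^L$. Let $g_1,\dots,g_l$ be \emph{adapted}, meaning that $g_i$ is a process conditionally on $x,g_1,\dots,g_{i-1}$. Put
$$W(n)=\Psi(n-x)g_1(n)\cdots g_l(n).$$
A \emph{tree} with top $I$ is a collection $\T\ni I$ of dyadic subintervals of $I$ that contains the parent of each of its members other than $I$.

\begin{theorem}\label{tree}
There are constants $C_0,C_1,t_0$ with the following property. Let $t\ge\max(d,t_0)$, $e^{-t}\le\eps\le1$ and $Q=(At/\eps)^{C_0}$. Suppose that $f,F:\Z\to[0,1]$ satisfy $[f-F]_{Q,J}\le\eta$ for all $J$ in a tree $\T$. Then, with probability at least $1-e^{-t}$,
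\begin{equation}\label{treeconc}
\E_J\big(f-(1+\eps)^lF\big)W\le C_1(\eta+e^{-t})\quad\text{for all }J\in\T\text{ containing }x.
\end{equation}
\end{theorem}

Write $P=At/\eps$. We begin with the step that uses \eqref{hyp}.

\begin{lemma}\label{label}
Let $H:I\to\mathbb N$ take at most $\exp\exp(P^2)$ values, and put $J_n=n+[H(n)]$. With probability at least $1-e^{-9t}$, every dyadic $J\subseteq I$ containing $x$ satisfies
$$\E_{n\in J}\E_{J_n}\big(f-(1+\eps)^lF\big)W\lesssim\E_{n\in J}[f-F]_{\poly(P),J_n}+e^{-t}.$$
\end{lemma}
\begin{proof}
Put
$$u_i=f-(1+\eps)^iF,\qquad w_i=\Psi(\cdot-x)u_ig_1\cdots g_i,\qquad X_i(n)=[w_i]_{Q_i,J_n},$$
where $Q_l=2$ and $Q_{i-1}=\poly(PQ_i)$. Then $\E_{J_n}w_l\le X_l(n)$ and $X_0(n)\le[f-F]_{\poly(P),J_n}$. So it suffices to show, for each $i$, that with probability at least $1-e^{-10t}$,
\begin{equation}\label{step}
\E_JX_i\lesssim\E_JX_{i-1}+e^{-t}\quad\text{for all dyadic }J\subseteq I\text{ containing }x.
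\end{equation}

\emph{Labels.} Take $m,Q',\varphi$ from Corollary \ref{sample}, applied with $Q_i$. Let $p=\poly(PQ_i)$ be large, and let $r=\lceil Cpe^{2t}\rceil$. For each value of $H$, choose a prime $N\in[4H,8H]$ and draw $r$ independent sample vectors. Denote all these vectors together by $a$.

The \emph{label} $\kappa(n)$ consists of $H(n)$ and the values of $\Psi(\cdot-x),u_i,g_1,\dots,g_{i-1}$ at the $mr$ sample points translated by $n$, rounded to multiples of $e^{-t}$. The values of $\Psi$ are rounded at random, with probabilities given by hat functions. For given $a$ and $H$, the probability of a pattern $\pi$ for $\Psi$ is then $\Psi_\pi(n-x)$, where the $\Psi_\pi$ are niltests of degree $s$ with sum $1$.

Given a label $\kappa$, let $Y_\kappa(n)$ be the mean of $\varphi$ over the $r$ samples of $w_i1_{n+[H]}$, where $H$ and all factors other than $g_i$ are read from $\kappa$. Condition on $x,g_1,\dots,g_{i-1}$. For fixed $a$ and $\kappa$, the sequence $Y_\kappa$ is stationary. Let $\theta_\kappa$ be the least number that it exceeds with probability at most $e^{-p/2}$, and put $B_\kappa(n)=1_{Y_\kappa(n)>\theta_\kappa}$. Write $\EE'$ for the expectation over $a$ and the rounding. By Corollary \ref{sample},
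\begin{equation}\label{split}
X_i(n)\lesssim\EE'\theta_{\kappa(n)}+\EE'B_{\kappa(n)}(n)+e^{-t}.
\end{equation}

\emph{The thresholds.} Fix $n$. By Corollaries \ref{shift} and \ref{sample} and Hoeffding's inequality,
$$Y_{\kappa(n)}(n)\le C(X_{i-1}(n)+e^{-t})$$
except with probability $2e^{-p}$ in $g_i$, $a$ and the rounding. Hence $\theta_{\kappa(n)}$ exceeds the right side with probability at most $2e^{-p/2}$. So $\EE'\theta_{\kappa(n)}\lesssim X_{i-1}(n)+e^{-t}$ for every $n$.

\emph{The exceptional part.} Let $D=(e^{P^2}mrt)^C$. Then $D\ge\max(2d,p)$, there are at most $e^D$ labels, and the $\Psi_\pi$ have complexity at most $D$. Fix $a$. The probability that $\kappa(x+n)=\kappa$ is a product
$$\Psi_\pi(n)\,G_0(n)G_1(n)\cdots G_{i-1}(n).$$
Here $G_0$ indicates the value of $H$ and the pattern of $u_i$ at $x+n$. We extend it periodically from $I$, so that it is a process in the random variable $x$. For $j\ge1$, $G_j$ indicates the pattern of $g_j$, and is conditionally a process.

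We apply the definition \eqref{defR} to $B_\kappa,G_{i-1},\dots,G_0$, in this order, and sum over the labels. The first application gives a factor $e^{-p/2}+e^{-D}$. Each later one gives a factor at most $2$, because the probabilities of the patterns add up to one. Thus
$$\EE\max_{J\ni x}\E_{n\in J}\EE'B_{\kappa(n)}(n)\lesssim e^{-p/2}K_{i+1}(D)\max_{a,H}\sum_\pi(\M\Psi_\pi+e^{-D}).$$

The $\Psi_\pi$ are functions of one orbit. By Corollary \ref{few}, each $\M\Psi_\pi$ is at most $e^{-D}$ plus the sum of the smoothed averages of $\Psi_\pi$ over a common set of $\poly(D)$ scales. Since $\sum\Psi_\pi=1$, the sum over $\pi$ is at most $\poly(D)$.

By \eqref{hyp}, the whole expression is at most $e^{-p/2}D^{A+C}$. As $A\le P$ and $\log D\lesssim P^2+\log m+\log p$, a choice $p=\poly(PQ_i)$ makes this less than $e^{-11t}$. Markov's inequality and \eqref{split} give \eqref{step}.
\end{proof}

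\begin{lemma}\label{special}
For suitable constants, \eqref{treeconc} holds with probability at least $1-e^{-8t}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $L+1\le\exp\exp(P^2)$;
\item[(b)] $f$ and $F$ are nilsequences of complexity at most $\exp\exp(P^2/2)$.
\end{enumerate}
In case (b), the degree of $f$ and $F$ affects only $t_0$.
\end{lemma}
\begin{proof}
The \emph{leaves} of $\T$ are its singletons, together with the dyadic intervals outside $\T$ whose parent is in $\T$. Each $J\in\T$ is a disjoint union of leaves. On a leaf $J'$, let $H_0$ be the largest power of two not exceeding $\max(1,e^{-t}|J'|)$. If $H\le H_0$ is constant on leaves and $w$ is bounded, then for $J\in\T$,
\begin{equation}\label{window}
\E_Jw=\E_{n\in J}\E_{n+[H(n)]}w+O(e^{-t}).
\end{equation}
Put $u=f-F$. If $Q\ge\poly(Q't)$, we also have
\begin{equation}\label{glue}
\E_{n\in J}[u]_{Q',n+[H_0(n)]}\lesssim\eta+e^{-t}\qquad(J\in\T).
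\end{equation}
To see this, take nearly optimal tests on the windows contained in a leaf, cut each off to its window, and add them with weight $1/H_0$. By Jensen's inequality the sum is an admissible test of complexity $Q$ on the smallest member of $\T$ containing the leaf. In case (a), apply Lemma \ref{label} with $H=H_0$.

In case (b) we replace $H_0$ by a function with few values. Take $m,Q',\varphi$ from Corollary \ref{sample}, for the complexity $\poly(P)$ of Lemma \ref{label}. For $j\ge m^2$ put
$$X_j(n)=\EE\,\varphi\big((u1_{n+[2^j]})(n+a)\big).$$
Here $N$ is also random, uniform among the integers in $[2^{j+2},2^{j+3}]$ congruent to $1$ modulo $m!$, and $a_i$ is the residue of $y+hi$ for uniform $y,h\in[N]$.

This is a weighted sum over $v=(y,h,N)$. The residues have the form $a_i=y+hi-bN$, where the integers $b$ are constant on the regions cut out by $O(m^2)$ hyperplanes in $2^{-j}v$. We smooth the weight near these hyperplanes, near those where $a_i=2^j$, and near the boundary of its support. This changes $X_j$ by $O(e^{-t})$, uniformly in $n$ and $j$. The resulting $\tilde X_j$ has the form in Corollary \ref{few}. Its orbit consists of $N/m!$ and the orbit of $u$ at the $m^2$ points $n+y+hi-bN$.

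We obtain a set $\Sc$, to which we add all $j\le m^2$, such that $|\Sc|\le\exp\exp(P^2)$ and $Z=\sum_{j\notin\Sc,\ 2^j\le|I|}|\tilde X_j-\tilde X_{j-1}|$ has mean at most $e^{-20t}$ on $I$. By Doob's inequality, except with probability $e^{-19t}$, we have $\E_JZ\le e^{-t}$ for all dyadic $J\subseteq I$ containing $x$.

Let $H(n)$ be the largest $2^j\le H_0(n)$ with $j\in\Sc$. Using both halves of Corollary \ref{sample} when $H(n)\ne H_0(n)$, we get
$$[u]_{\poly(P),n+[H(n)]}\lesssim[u]_{Q',n+[H_0(n)]}+Z(n)+e^{-t}.$$
Now apply Lemma \ref{label}, \eqref{window} and \eqref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Fix $C_0$, and the degree attached to $Q$, as in Lemma \ref{special}. By case (a), the theorem holds when $t$ is large in terms of $L$. We assume it for $6t$ and prove it for $t$. Put $Q_*=(6Ate^t)^{C_0}\ge Q$, with the same degree.

We construct approximations $\tilde f,\tilde F$, starting from zero and visiting the members of $\T$ from the top down. Suppose that $[\pm(f-\tilde f)]_{Q_*,J}>e^{-2t}$ for one of the signs. Sample $e^{O(Q_*)}$ terms from a witnessing mixture, and truncate at height $e^3$. This changes the mixture by $O(e^{-3t})$ in $L^1(J)$. We obtain a niltest $T$ of complexity $e^{O(Q_*)}$ with $\pm\E_J(f-\tilde f)T\gtrsim e^{-2t}$.

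On $J$, replace $\tilde f$ by the truncation of $\tilde f\pm ce^{-2t}T$ to $[0,1]$. This decreases $\E_J|f-\tilde f|^2$ by at least $c'e^{-4t}$. Treat $F$ in the same way, and leave $J$ only when
\begin{equation}\label{regular}
[\pm(f-\tilde f)]_{Q_*,J}\le e^{-2t},\qquad[\pm(F-\tilde F)]_{Q_*,J}\le e^{-2t}.
\end{equation}

The updated intervals have total length $O(e^{4t}|I|)$, counted with multiplicity. So, except with probability $O(e^{-2t})$, the point $x$ meets at most $e^{6t}$ updates. The updates split $\T$ into trees on which $\tilde f$ and $\tilde F$ are fixed. On the trees preceded by at most $e^{6t}$ updates, these functions are nilsequences of the fixed degree and of complexity $e^{O(Q_*)}$. This is at most $\exp\exp(P^2/2)$ if $t_0$ is large.

On each such tree, condition on $x$ belonging to its top. Since $[\tilde f-\tilde F]_{Q,J}\le\eta+2e^{-2t}$, Lemma \ref{special}(b) gives
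$$\E_J\big(\tilde f-(1+\eps)^l\tilde F\big)W\le C(\eta+e^{-t}).$$
By \eqref{regular}, the inductive hypothesis applies to the pairs $(f,\tilde f)$ and $(\tilde F,F)$, with $6t$ and $e^{-t}$ in place of $t$ and $\eps$. It shows that $\E_J(f-\tilde f)W$ and $\E_J(\tilde F-F)W$ are at most $2C_1e^{-2t}+O(e^{-t})$.

Adding these bounds gives \eqref{treeconc}, if $C_1$ and $t_0$ are large. The total probability of failure is $O(e^{-2t}+e^{4t}e^{-6t})\le e^{-t}$.
\end{proof}

\section{Proof of Theorem \ref{finite}}\label{sec:last}

The case $l=1$ is Proposition \ref{one}. Assume the theorem for up to $l$ processes and all degrees, and fix $s$ and $L$. We will show that \eqref{hyp} implies
\begin{equation}\label{gain}
K_{l+1}(d)\le(Ad)^C,
\end{equation}
with $C$ independent of $A$, $d$ and $L$.

This suffices. Choose $A$ larger than the exponents already known for degree $s$, and so large that $(Ad)^C\le d^A$ for all $d\ge2$. Summing over the scales gives $K_{l+1}(D)\le L+1$, so $K_{l+1}(D)\le D^A$ for large $D$. By \eqref{gain}, this inequality passes from all $D\ge2d$ to $d$. It therefore holds for all $d\ge2$.

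\subsection{Reduction to dyadic intervals}
Let $I=[2^L]$. For $x\in I$ and a sequence $g$, define the family
$$w^x[g]=\big(2^{-j}\Psi(n)g(x+n)1_{I_j(x)}(x+n)\big)_{j\le L}.$$
If $j<L$ and $|n|<2^j$, then $x+n\in I_{j+1}(x)$ for at least half of the points $x$. For a process $g$, sublinearity and stationarity give
$$\EE R_l^d(\Psi g)\le\M\Psi\cdot\EE g+4\,\EE\,\E_{x\in I}R_l^d(w^x[g]).$$
So \eqref{gain} will follow once we prove, for each fixed $g:I\to[0,1]$,
\begin{equation}\label{goal}
\E_{x\in I}R_l^d(w^x[g])\le\poly(Ad)(\M\Psi+e^{-d})(\E_Ig+e^{-d}).
\end{equation}

\subsection{Construction of the majorant}
Put $\eta=e^{-(l+3)d}$, $U=\lceil\eta^{-2}\rceil$, $t=Cd^2$ with $C$ large, and $Q=(At)^{C_0}$. Let $\lambda_i=2^{i+1}e^{-d}$, and let $r\lesssim d$ be the least index with $\lambda_r\ge1$.

We maintain a decomposition $g=f_0+\dots+f_r$ and functions $\Phi_i$ with $0\le f_i\le\Phi_i$. Initially $f_0=g$, $\Phi_0=1$, and the others vanish. Visit the dyadic subintervals of $I$ from the top down. Whenever $[f_i-\lambda_i\Phi_i]_{Q,J}>\eta$, which forces $i<r$, take a witness $V$ and put $T=\min(V/e,1)1_J$. Since $\E_J(V/e-1)_+\le e^{-t}$,
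\begin{equation}\label{update}
\E_J(f_i-\lambda_i\Phi_i)T\ge\eta/3.
\end{equation}
Move $f_iT$ from $f_i$ to $f_{i+1}$, and add $\Phi_iT$ to $\Phi_{i+1}$. Repeat until no violation remains on $J$. If the number of updates on $J$ and its ancestors reaches $U$, abandon $J$ and its subintervals.

Each unit of mass moves at most $r$ times. By \eqref{update}, the updated intervals have total length at most $3r|I|/\eta$. So the abandoned intervals cover a fraction $O(r\eta)$ of $I$. Also, the mass that enters level $i+1$ is at most that of $g$. Thus \eqref{update} gives $\lambda_i\E_I\Phi_{i+1}\le\E_Ig$, and
\begin{equation}\label{mass}
\sum_i\lambda_i\E_I\Phi_i\lesssim d\,\E_Ig+e^{-d}.
\end{equation}

For $J$ not abandoned, let $F_J$ be the function $\sum_i\lambda_i\Phi_i$ on $J$ at the moment we leave $J$. For abandoned $J$ put $F_J=0$. In the first case
$$[g-F_J]_{Q,J}\le(r+1)\eta,\qquad F_J\le B:=2(r+1)U^r=e^{O(d^2)}.$$
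The intervals that are not abandoned split into trees, on each of which the $F_J$ are restrictions of one function. The tops have total length at most $(U+1)|I|$.

\subsection{Replacing $g$ by its majorant}
By \eqref{defR}, $R_l^d(w^x[g])$ is the supremum of
$$\EE\Big[R_0^d\big(w^x[g]\,g_1\cdots g_l\big)\prod_i(\mu_i+e^{-d})^{-1}\Big]$$
over adapted $g_i$ with conditional means $\mu_i$. Nearly optimal choices can be made measurably, because the functionals are continuous in finitely many coordinates. The product is at most $e^{ld}$.

Apply Theorem \ref{tree} on each tree, with $\eps=1$, to $g/B$ and $F_J/B$. Define $w^x[F]$ like $w^x[g]$, using $F_{I_j(x)}$ at scale $j$. We obtain
\begin{equation}\label{replace}
\E_xR_l^d(w^x[g])\le2^l\,\E_xR_l^d(w^x[F])+O\big(e^{ld}(r\eta+BUe^{-t})\big).
\end{equation}
The last term is $O(e^{-2d})$.

\subsection{The estimate for the majorant}
Each $\Phi_i$ is a sum of products of $i$ functions $T$, coming from updates on nested intervals. Index these products, for all $i$, by $\sigma$. Let $\lambda_\sigma$ be the corresponding $\lambda_i$, let $J_\sigma$ be the smallest of the intervals, and let $V_\sigma$ be the product of the untruncated mixtures $V/e$. For $i=0$ take $J_\sigma=I$ and $V_\sigma=1$. Then
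$$F_J\le\sum_{J_\sigma\supseteq J}\lambda_\sigma V_\sigma\quad\text{on }J.$$
Each $V_\sigma$ is a mixture of complexity $\poly(Ad)$, and each point lies in at most $(r+1)U^r$ of the intervals $J_\sigma$.

Removing the truncations adds little mass. Number the updates along each branch by $1,\dots,U$. Those with a given number have disjoint intervals, so their witnesses form a single function of $L^t(I)$ norm at most $1$. This function exceeds $e$ on a fraction at most $e^{-t}$ of $I$. By H\"older's inequality and \eqref{mass},
\begin{equation}\label{mass2}
\sum_\sigma\lambda_\sigma\frac{|J_\sigma|}{|I|}\E_{J_\sigma}V_\sigma\lesssim d\,\E_Ig+e^{-d}+rU^r(re^{-t})^{1/2}\lesssim d\,\E_Ig+e^{-d}.
\end{equation}

Now let $S$ be one of the niltests in $V_\sigma$, and let $|J_\sigma|=2^j$. It enters $w^x[F]$ only for $x\in J_\sigma$, and only at scales up to $j$. Let $D=\poly(Ad)$ be large. Choose a Lipschitz cutoff $\chi$ of period $4|J_\sigma|$ that equals $1$ on $J_\sigma$ and, modulo its period, is supported within distance $e^{-D}|J_\sigma|$ of $J_\sigma$.

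For each $x$, the sequence $\Psi(n)(\chi S)(x+n)$ is a niltest of complexity $\poly(D)$. Its degree depends only on $l$ and $s$. Apply Theorem \ref{finite} to it, for $l$ processes and with $j$ in place of $L$. Then average over $x\in J_\sigma$ using Proposition \ref{one}, where the process is a random translate of the periodic extension of $\chi S$ from the concentric interval of length $4|J_\sigma|$. The contribution of $S$, averaged over $J_\sigma$, is at most
$$\poly(Ad)\big((\M\Psi+e^{-d})\,\E_{J_\sigma}S+e^{-D}\big).$$

Sum this over all $S$ and $\sigma$, with their coefficients and the weights $\lambda_\sigma|J_\sigma|/|I|$. For $D$ large enough, the terms $e^{-D}$ add up to at most $e^{-2d}$. The other terms are controlled by \eqref{mass2}. Together with \eqref{replace}, this proves \eqref{goal}, and with it Theorems \ref{finite}, \ref{maximal} and \ref{main}. \qed

\end{document}
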